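\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Round Complexity of Training Linear Classifiers\\ with Private or Bandwidth-Limited Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Distributed methods for training linear models, such as accelerated \textsc{CoCoA+}, use a number of communication rounds that is polynomial in the parameters of the problem. We ask whether this is necessary when the machines cannot hand over their examples, because their messages are short or must be locally differentially private. For unrestricted protocols, it was known only that one round does not suffice. In this paper, it is shown that finding a linear classifier with inverse-polynomial error on data with margin $\gamma$ takes $\gamma^{-2/3+o(1)}$ rounds. The lower bound holds for every polynomial number of machines and assumes nothing about how messages are computed. It is matched by a private protocol in which each machine sends one bit. The same exponent is optimal for logistic regression, and polynomially many rounds are necessary for soft-margin support vector machines.
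\end{abstract}

\section{Introduction}

A distributed training method alternates between work on the machines and rounds of communication, and the number of rounds often determines its running time. The \textsc{CoCoA} framework \cite{cocoa} was designed to reduce this number. Ma, Jaggi, Curtis, Srebro and Tak\'a\v{c} \cite{acc} accelerated it, so that a support vector machine (SVM) with regularization parameter $\lambda$ is trained to accuracy $\epsilon$ in $\mathcal O(1/\sqrt{\lambda\epsilon})$ rounds. One would like to know whether a different method could do with a constant or logarithmic number.

The answer depends on what a machine may reveal. If examples can be sent, then one round is enough, since a server can collect a sample and train on it. In federated learning this is usually not allowed. The data are spread over very many devices, and each may disclose only a little. In this paper, we determine the number of rounds needed in that setting.

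\subsection{Preliminaries}

An example $(x,y)$ with $x\in\R^d$, $\|x\|\le1$ and $y=\pm1$ is represented by $a=yx$. For a distribution $\D$ of examples, let $\err_\D(w):=\Pr_{a\sim\D}[a^\top w\le0]$. We say that $\D$ has \emph{margin} $\gamma$ if some unit vector $w$ has $a^\top w\ge\gamma$ almost surely. Besides finding $w$ with small error, we consider logistic regression and the SVM, i.e.,
\begin{align}
\min_{\|w\|\le R}\ &\Big[\,F(w):=\E_\D\ln\big(1+e^{-a^\top w}\big)\Big]\quad\text{and}\label{eq:logistic}\\
\min_{w\in\R^d}\ &\Big[\,\E_\D\max\{0,1-a^\top w\}+\tfrac\lambda2\|w\|^2\Big].\label{eq:svm}
\end{align}

There are $K$ machines, each holding one independent example from $\D$. In each of $T$ rounds, the machines simultaneously broadcast messages from a countable set. A message may depend arbitrarily on the sender's example, on all earlier messages, and on public and private coins. The output is a vector $w$ computed from the transcript.

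Fix the public coins. Let $\Pi_t$ be the transcript of the first $t$ rounds, and let $Q_{i,t}(\cdot\mid a,\Pi_{t-1})$ be the law of the message $y_{i,t}$ of machine $i$ when it holds $a$. Put $\Lambda_{i,t}(a):=\prod_{t'\le t}Q_{i,t'}(y_{i,t'}\mid a,\Pi_{t'-1})$. Our only restriction is the following.

\begin{assumption}[$b$-limited protocols]\label{asm}
There are laws $\bar Q_{i,t}(\cdot\mid\Pi_{t-1})$, not depending on the examples, such that for all $i$, $t$, $a$ and all transcripts that can occur,
\[
\Lambda_{i,t}(a)\le e^b\,\bar\Lambda_{i,t},\qquad\text{where}\quad\bar\Lambda_{i,t}:=\textstyle\prod_{t'\le t}\bar Q_{i,t'}(y_{i,t'}\mid\Pi_{t'-1}).
\]
\end{assumption}

This covers two standard cases. The first is that each machine sends at most $b$ bits in total, with message lengths determined by the earlier transcript; take $\bar Q$ to be uniform. The second is that the transcript is $b$-differentially private with respect to each example, with no limit on message length; take $\bar Q$ to be the law for a fixed example. In both cases a machine may speak in many rounds.

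\subsection{Motivation and Literature Review}

Locally private and bit-limited protocols are closely related to statistical queries \cite{kearns,klnrs,svw}, and can therefore run gradient methods. Smith, Thakurta and Upadhyay \cite{stu} asked how much interaction such protocols need for convex learning problems. They proved lower bounds for methods that see the objective only near the points they query. Polynomial lower bounds are known for local oracles \cite{nem,dg,bubeck} and for span-restricted distributed methods \cite{as}. These results do not apply to a protocol that asks arbitrary questions about the examples, for instance about their higher moments.

Much less is known without such restrictions. Daniely and Feldman \cite{danf} studied protocols with label-independent adaptivity. The closest work to ours is that of Dagan and Feldman \cite{dagf}, who showed that a \emph{one-round} protocol needs exponentially many machines to learn a large-margin classifier or to minimize a convex loss of a linear predictor. Separations between larger numbers of rounds are known for problems built for that purpose \cite{jmnr}. To our knowledge, two-round protocols with polynomially many machines had not been excluded for the problems above.

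Round lower bounds for exact linear programming \cite{akz} are of a different kind. They rely on a few decisive constraints among more examples than can be communicated. Here, every set of examples that affects the answer has inverse-polynomial probability, and the total communication may exceed the size of a sufficient sample by any polynomial factor.

On the algorithmic side, ball acceleration \cite{carmon} solves \eqref{eq:logistic} with $\tilde{\mathcal O}(R^{2/3})$ linear systems. Karmarkar, O'Carroll and Sidford \cite{kos1,kos2} find a separator with $\tilde{\mathcal O}(\gamma^{-2/3})$ matrix-vector products, which Kornowski and Shamir \cite{ks} showed to be nearly optimal for deterministic methods in that oracle model.

\subsection{Contributions}

Our results are as follows.
\begin{itemize}
\item We prove that, for all $\eta>0$ and $C\ge1$, there is an accuracy $\epsilon=\gamma^{\mathcal O(1)}$ at which every $b$-limited protocol with $\epsilon^{-C}$ machines needs more than $\gamma^{-2/3+\eta}$ rounds to find $w$ with $\err_\D(w)\le\epsilon$ (Theorem~\ref{thm:lower}). The dimension is at most $1/\epsilon$, and $b$ may be a small power of $1/\gamma$. This is our main result.
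\item We show that $\gamma^{-2/3}$ rounds suffice, up to logarithmic factors, with polynomially many machines that each send one private bit (Theorem~\ref{thm:upper}). This part adapts ball acceleration \cite{carmon}.
\item We deduce that the optimal number of rounds for \eqref{eq:logistic} is $R^{2/3+o(1)}$, and that \eqref{eq:svm} needs a number of rounds polynomial in $1/(\lambda\epsilon)$. The lower bounds also hold for the empirical problems, and for every method that accesses the data through approximate averages.
\end{itemize}

The lower bound uses four known ideas: pointer chasing \cite{nw}, hiding a direction in a Gaussian by matching moments \cite{dks}, searching for a first difference with hashes \cite{nisan}, and multiplying constraints by indicators \cite{sa}. The new step is a way of combining them (Lemma~\ref{lem:identity}) in which the errors of the individual pointers do not add up. This makes the exponent $2/3$ independent of the number of machines.

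\subsection{Organization}

Section~\ref{sec:alg} presents the protocol. Section~\ref{sec:instance} constructs the hard distributions. Section~\ref{sec:analysis} proves the lower bound and derives its consequences.

\section{An Accelerated One-Bit Protocol}\label{sec:alg}

In this section, we solve \eqref{eq:logistic}. We describe how averages are estimated, then a local subproblem, and then the outer method.

\subsection{Averages}\label{sec:avg}

To estimate $\E_\D\psi(a)$ for a function $\psi$ with values in $[-1,1]$, a machine that has not yet spoken sends a random sign with mean $\psi(a)/3$. This bit is $(\ln2)$-differentially private. By Hoeffding's inequality, $\mathcal O(\xi^{-2}\ln(1/\beta))$ machines give error at most $\xi$ with probability $1-\beta$. One round therefore provides $F$, $\nabla F$ and $\nabla^2F$ at polynomially many points, to any inverse-polynomial accuracy. We choose $\beta$ so that, with probability $9/10$, all estimates below are accurate, and we assume that they are.

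\subsection{Subproblem}

\begin{lemma}\label{lem:sub}
Let $\mathcal K$ be a closed convex set contained in the ball of radius $1/2$ around a point $y\in\mathcal K$. In $\mathcal O(\ln(2/\xi))$ rounds, one can find $x\in\mathcal K$ and $\hat F$ with $F(x)\le\min_{\mathcal K}F+\xi$ and $F(x)\le\hat F\le F(x)+\xi$.
\end{lemma}
\begin{proof}
The third derivative of the logistic loss is bounded in absolute value by its second derivative. Hence $\frac12H\preceq\nabla^2F\preceq2H$ on $\mathcal K$, where $H:=\nabla^2F(y)$. Starting from $y$, repeatedly replace $x$ by a minimizer over $x'\in\mathcal K$ of the upper bound
\[
F(x)+\nabla F(x)^\top(x'-x)+(x'-x)^\top H(x'-x),
\]
using estimates of $\nabla F(x)$ and $H$ with norm error at most $\xi/20$. Let $x^\circ$ minimize $F$ on $\mathcal K$. At $x'=x+(x^\circ-x)/4$, the bound is at most $F(x)-\frac14(F(x)-F(x^\circ))$. Thus a suboptimality $\delta$ becomes at most $\frac34\delta+\xi/5$, and initially $\delta\le1$. One more round gives $\hat F$.
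\end{proof}

\subsection{Algorithm}

Algorithm~\ref{alg} keeps an iterate $x$, an upper bound $U$ on $F(x)$, and an auxiliary point $z$. Each step either lowers $U$ toward a target or moves $z$ closer to a solution. The target $V$ is a guess of the optimal value, and all guesses are tried in parallel.

\begin{algorithm}[ht]
\caption{One-bit accelerated logistic regression}\label{alg}
\begin{algorithmic}[1]
\STATE set $\theta:=R^{-2/3}$, $r:=1/(2\theta)$, $\kappa:=r^2/(8R^2)$ and $\xi:=\kappa\theta\epsilon$
\FOR{$V\in\epsilon\mathbb Z\cap[0,2]$ in parallel}
\STATE set $x:=0$, $z:=0$ and $U:=1$
\FOR{$\lceil R^{2/3}(8+\ln(1/\epsilon))\rceil$ steps}
\STATE let $G(v):=F((1-\theta)x+\theta v)$ and $\mathcal V:=\{v:\|v\|\le R,\ \|v-z\|\le r\}$
\STATE by Lemma~\ref{lem:sub}, find a $\xi$-minimizer $v$ of $G$ on $\mathcal V$ and $\hat G\in[G(v),G(v)+\xi]$
\STATE set $U^+:=(1-\theta)U+\theta(V+2\epsilon)$
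\STATE \textbf{if} $\hat G\le U^+$ \textbf{then} set $x:=(1-\theta)x+\theta v$ and $U:=U^+$ \textbf{else} set $z:=v$
\ENDFOR
\ENDFOR
\STATE return the $x$ of the run with the smallest $U$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Let $R\ge1$ and $\epsilon\le1/2$. With probability $9/10$, Algorithm~\ref{alg} solves \eqref{eq:logistic} to accuracy $4\epsilon$. It uses $\mathcal O(R^{2/3}\ln^2(R/\epsilon))$ rounds and at most $(dR/\epsilon)^{\mathcal O(1)}$ machines, each sending one private bit. Consequently, on data with margin $\gamma$, error $\epsilon$ is reached in $\mathcal O(\gamma^{-2/3}\ln^3(1/(\gamma\epsilon)))$ rounds.
\end{theorem}
\begin{proof}
Every run maintains $F(x)\le U$. Let $w_\star$ be optimal, and consider the run with $F(w_\star)\le V\le F(w_\star)+\epsilon$. By convexity, $G(w_\star)\le U^+-2\theta\epsilon$.

Suppose that the test fails. Then $G(v)>G(w_\star)+\theta\epsilon$, so $v':=(1-\kappa)v+\kappa w_\star$ has $G(v')<G(v)-\xi$. Hence $v'\notin\mathcal V$, and
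\[
r^2<\|v'-z\|^2=(1-\kappa)\|v-z\|^2+\kappa\|w_\star-z\|^2-\kappa(1-\kappa)\|w_\star-v\|^2 .
\]
Since $\|v-z\|\le r$ and $\kappa\|w_\star-v\|^2\le r^2/2$, this gives $\|w_\star-v\|^2\le\|w_\star-z\|^2-r^2/2$. The test therefore fails at most $2R^2/r^2=8R^{2/3}$ times. Every other step multiplies $U-V-2\epsilon$ by $1-\theta$, so at the end $U\le V+3\epsilon$.

For the last claim, take $R=\ln(8/\epsilon)/\gamma$, so that $F(w_\star)\le\epsilon/8$. Solve to accuracy $\epsilon/8$ and use $\err_\D\le F/\ln2$.
\end{proof}

\section{The Hard Distributions}\label{sec:instance}

The hard distribution depends on hidden random strings $u_1,\dots,u_k$, and a protocol can discover $u_t$ only after it knows $u_{t-1}$. Each example is a linear constraint on $w$. The constraints should force a good $w$ to correlate with $u_1$, then with $u_2$, and so on.

The difficulty is that a constraint can be hidden only by adding noise to it. If each of the $k$ links loses an amount $\delta$ of correlation, a direct chain needs $\delta<1/k$. Our method of hiding such a precise constraint against $\epsilon^{-C}$ machines would then give an exponent that tends to zero as $C$ grows. We avoid this by multiplying the constraints by indicator functions, called gates, that search for the first link at which the correlation is lost. The gates at each depth of the search sum to one, so the loss is paid about once per depth.

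\subsection{Parameters and Relations}

Fix $\eta\in(0,1/2)$ and an integer $C\ge1$. Choose integers $B\ge2$ and then $s\ge2$ such that
\begin{equation}\label{eq:const}
2\cdot7^{12C+8}\le B^{\eta/3}\qquad\text{and}\qquad(2s+2)^{B/2}\le B^{s\eta/3}.
\end{equation}
These are constants. The growing parameter is an integer $\ell$, which is always assumed to be large enough. Set
\begin{gather*}
q:=s+1,\qquad L:=s\ell,\qquad k:=B^L,\qquad S:=7^\ell,\qquad m:=S^{12C+8},\qquad D:=m^2(2q)^{B\ell},\\
N:=(B+1)(B\ell+2),\qquad\delta:=\frac1{4N(L+1)},\qquad\mu:=\frac1{8Nk}.
\end{gather*}

Let $Z$ be the set of arrays $z=(z_{t,\sigma})$ with entries in $[q]$, indexed by $0\le t\le k$ and $\sigma\in[m]$, in which row $0$ consists of ones. The hidden array $u$ is uniform in $Z$, and $u_t$ denotes its row $t$.

For $c\in[q]$, let $\phi(c):=\sqrt{q/(q-1)}\,(e_c-\one/q)\in\R^q$. These unit vectors sum to zero. For $I\subseteq\{0,\dots,k\}$, define
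\[
\Phi_I(z):=m^{-1/2}\bigoplus_{\sigma\in[m]}\bigotimes_{t\in I}\phi(z_{t,\sigma}),\qquad
Y_I(z):=\ip{\Phi_I(u)}{\Phi_I(z)}=\frac1m\sum_{\sigma}\prod_{t\in I}X_{t,\sigma}(z),
\]
where $X_{t,\sigma}(z):=\ip{\phi(u_{t,\sigma})}{\phi(z_{t,\sigma})}$. Each $\Phi_I(z)$ is a unit vector, $Y_\emptyset=Y_{\{0\}}=1$, and
\begin{equation}\label{eq:ind}
\one[z_{t,\sigma}=u_{t,\sigma}]=\tfrac1q+\tfrac{q-1}qX_{t,\sigma}(z),\qquad
\one[z_{t,\sigma}\ne u_{t,\sigma}]=\tfrac{q-1}q\big(1-X_{t,\sigma}(z)\big).
\end{equation}

A \emph{term} is a pair $\tau=(I,t)$. Its \emph{time} is $\max(I\cup\{t\})$, and we put $\Phi_\tau:=\Phi_I\otimes\Phi_{\{t\}}$. A \emph{relation} is a nonzero formal combination $\Psi=\sum_\tau\alpha_\tau\tau$ with $\sum_\tau\alpha_\tau=0$ whose terms have times differing by at most one. Its time is the largest of these times, and its weight is $|\Psi|:=\sum_\tau|\alpha_\tau|$. It defines the function $\Psi(z):=\sum_{\tau=(I,t)}\alpha_\tau Y_I(z)Y_{\{t\}}(z)$, and the unit vectors
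\[
\Omega_\Psi(z):=\bigoplus_{\tau:\,\alpha_\tau\ne0}\sqrt{|\alpha_\tau|/|\Psi|}\;\Phi_\tau(z),\qquad
\omega_\Psi:=\bigoplus_{\tau:\,\alpha_\tau\ne0}\operatorname{sign}(\alpha_\tau)\sqrt{|\alpha_\tau|/|\Psi|}\;\Phi_\tau(u).
\]
We call their common dimension the dimension of $\Psi$. The map $\Omega_\Psi$ does not depend on $u$, and
\begin{equation}\label{eq:omega}
|\Psi|\,\ip{\omega_\Psi}{\Omega_\Psi(z)}=\Psi(z),\qquad\ip{\omega_\Psi}{\Omega_\Psi(u)}=0 .
\end{equation}

\subsection{Gates}

Consider the complete $B$-ary tree of depth $L$, which has at most $2k$ nodes. Each node $v$ has an interval $[l(v),r(v)]$, and the root has $[0,k]$. The interval of an internal node is cut at equally spaced points $t_0<t_1<\dots<t_B$, including its ends. Child number $e\in\{0,\dots,B-1\}$ receives $[t_e,t_{e+1}]$. The edge to this child \emph{passes} the tests $t_1,\dots,t_e$ and, if $e<B-1$, \emph{fails} the test $t_{e+1}$.

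Divide the $L$ levels of edges into $s$ consecutive \emph{tiers} of $\ell$ levels. Let $\mathsf P_{v,i}$ and $\mathsf F_{v,i}$ be the tests passed and failed in tier $i$ on the path to $v$. The tests on a path are distinct. Passed tests are at most $l(v)$, and failed tests are at least $r(v)$. A tier contains at most $(B-1)\ell$ tests of a path, of which at most $\ell$ are failed.

Given columns $\boldsymbol\sigma\in[m]^s$ and a guess $c_t\in[q]$ for each test on the path to $v$, the \emph{gate} is
\[
G_{v,\boldsymbol\sigma,c}(z):=\prod_{i=1}^s\ \prod_{t\in\mathsf P_{v,i}}\one[z_{t,\sigma_i}=c_t]\prod_{t\in\mathsf F_{v,i}}\one[z_{t,\sigma_i}\ne c_t].
\]
The \emph{correct} guess is $c_t=u_{t,\sigma_i}$ for the tests $t$ of tier $i$. Let $\bar G_v$ be the average over $\boldsymbol\sigma$ of the gates with correct guesses. For fixed $\boldsymbol\sigma$, these gates indicate the nodes visited by a decision tree. Hence
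\begin{equation}\label{eq:partition}
\textstyle\sum_v\bar G_v=L+1 .
\end{equation}

\begin{lemma}\label{lem:identity}
There are nonempty lists $\mathcal R_v$ of at most $N$ relations, with coefficients not depending on $u$, such that, as functions on $Z$,
\begin{equation}\label{eq:identity}
1-Y_{\{k\}}=\sum_v\bar G_v\sum_{\Psi\in\mathcal R_v}\Psi .
\end{equation}
Each relation has weight at most $6^\ell$ and dimension at most $D$.
\end{lemma}
\begin{proof}
Define the multilinear polynomials
\[
\chi_{v,i}(x):=\prod_{t\in\mathsf P_{v,i}}\Big(\tfrac1q+\tfrac{q-1}qx_t\Big)\prod_{t\in\mathsf F_{v,i}}(1-x_t).
\]
Let $\bar\chi_{v,i}$ be obtained by replacing each monomial $\prod_{t\in I}x_t$ by $Y_I$. Put $\Gamma_v:=\prod_i\bar\chi_{v,i}$ and $\Delta_v:=Y_{\{l(v)\}}-Y_{\{r(v)\}}$. By \eqref{eq:ind}, $\Gamma_v=\kappa_v\bar G_v$ for a constant $\kappa_v\le(1+1/s)^L\le e^\ell$.

The $\Delta_{v'}$ of the children of $v$ sum to $\Delta_v$, and $\Gamma_{\rm root}=1$. Telescoping down the tree gives
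\begin{equation}\label{eq:tele}
1-Y_{\{k\}}=\sum_{\text{leaves }v}\Gamma_v\Delta_v+\sum_{\text{edges }v\to v'}(\Gamma_v-\Gamma_{v'})\Delta_{v'} .
\end{equation}
For a leaf, $\Delta_v$ is a relation, since $r(v)=l(v)+1$. For an edge in tier $i$, the products $\Gamma_v$ and $\Gamma_{v'}$ differ only in their $i$th factor. Thus $\Gamma_v\bar\chi_{v',i}=\Gamma_{v'}\bar\chi_{v,i}$, and
\begin{equation}\label{eq:swap}
(\Gamma_v-\Gamma_{v'})\Delta_{v'}=\Gamma_v\,(1-\bar\chi_{v',i})\Delta_{v'}-\Gamma_{v'}\,(1-\bar\chi_{v,i})\Delta_{v'} .
\end{equation}

Let $\chi$ be either $\chi_{v',i}$ or $\chi_{v,i}$, and expand $(1-\bar\chi)\Delta_{v'}$ into terms $(I,l(v'))$ and $(I,r(v'))$. The coefficients of the terms of time at most $t$ sum to
\[
(1-\chi(x))\,(x_{l(v')}-x_{r(v')}),\qquad\text{evaluated at }x_{t'}=\one[t'\le t].
\]
If $l(v')\le t<r(v')$, then $x$ is $1$ on all passed tests and $0$ on all failed tests, so $\chi(x)=1$. Otherwise the second factor vanishes. The sum is therefore zero for every $t$. It follows that the terms of any one time form a relation, unless there are none.

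This splits $(1-\bar\chi)\Delta_{v'}$ into at most $B\ell+2$ relations. The coefficients of $\chi$ have absolute sum at most $2^\ell$, so each relation has weight at most $2^{\ell+2}$. Its dimension is at most $2m^2q(q+1)^{(B-1)\ell}\le D$.

Substitute \eqref{eq:swap} into \eqref{eq:tele}, and absorb the signs and the constants $\kappa_v$ into the relations. The weights become at most $4(2e)^\ell\le6^\ell$. A node receives relations from at most $B+1$ edges, or from one edge and its own leaf term, so it receives at most $N$. It receives at least one, because every edge has a test.
\end{proof}

\subsection{Examples}

A \emph{record} consists of a type and possibly a vector $\g$, and it determines a function $f$ on $Z$. The \emph{plain types} carry no vector. Their functions are
\begin{equation}\label{eq:plain}
1,\qquad G_{v,\boldsymbol\sigma,c}+\mu,\qquad\one[z_{k,\sigma}=c']+\mu,
\end{equation}
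for all choices of the indices. A \emph{hidden type} is a tuple $(v,\boldsymbol\sigma,c,\Psi)$ with $\Psi\in\mathcal R_v$, and its time is that of $\Psi$. It carries a vector $\g$ of the dimension of $\Psi$, and its function is
\begin{equation}\label{eq:hidden}
f(z)=G_{v,\boldsymbol\sigma,c}(z)\Big(\delta-\frac{|\Psi|}S\ip{\g}{\Omega_\Psi(z)}\Big)+\mu .
\end{equation}

We next turn functions into vectors. Let $\Xi(z)\in\R^d$ be the direct sum of the scalar $1$, the basis vectors $e_{z_{k,\sigma}}\in\R^q$ for $\sigma\in[m]$, and, for each triple $(v,\boldsymbol\sigma,\Psi)$ with $\Psi\in\mathcal R_v$, the tensor
\begin{equation}\label{eq:feature}
\bigotimes_{i=1}^s\Big[\bigotimes_{t\in\mathsf P_{v,i}}e_{z_{t,\sigma_i}}\otimes\bigotimes_{t\in\mathsf F_{v,i}}(1,e_{z_{t,\sigma_i}})\Big]\otimes(1,\Omega_\Psi(z)).
\end{equation}
Every function in \eqref{eq:plain} and \eqref{eq:hidden} has the form $f(z)=\ip a{\Xi(z)}$. Let $a_f$ be the shortest such $a$, which depends linearly on $f$. We write $w(f):=a_f^\top w$. The \emph{example} of a record is
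\[
a:=a_f/\max\{\|a_f\|,R_0\},\qquad R_0:=5\cdot2^{L/2}\sqrt D .
\]
The map from records to examples does not depend on $u$.

The number of types, $d$ and $k$ are all $e^{\mathcal O(\ell)}$. Fix a constant integer $j\ge2$ such that they are all at most $S^j$, and put $p:=S^{-2j-1}$. Let $H_n$ denote the Hermite polynomials that are orthonormal for the standard Gaussian measure.

\begin{lemma}\label{lem:h}
There is a real function $h=\sum_{n>2j}\hat h_nH_n$ with $|\hat h_n|\le2S^n/\sqrt{n!}$ and
\begin{equation}\label{eq:h}
p\,e^{Sx-S^2/2}\le1+h(x)\le2+e^{Sx-S^2/2}\qquad\text{for all }x\in\R .
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta_{-j},\dots,\beta_j$ be the Lagrange weights for evaluating a polynomial at $S$ from its values at the imaginary points $\mathrm il$, $|l|\le j$. Then $\sum_l\beta_l(\mathrm il)^n=S^n$ for $n\le2j$. Moreover, $\beta_{-l}=\overline{\beta_l}$ and $|\beta_l|\le(S+j)^{2j}$, so $p\sum_l|\beta_l|e^{l^2/2}\le1$. Put
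\[
h(x):=p\Big(e^{Sx-S^2/2}-\sum_{|l|\le j}\beta_l\,e^{\mathrm ilx+l^2/2}\Big).
\]
This is real and satisfies \eqref{eq:h}. The claims about its coefficients follow from the expansion $e^{\zeta x-\zeta^2/2}=\sum_n\zeta^nH_n(x)/\sqrt{n!}$, valid for complex $\zeta$.
\end{proof}

The law $P$ of a record, given $u$, is now defined as follows. The type is uniform. For a hidden type with relation $\Psi$, the vector $\g$ has density $1+h(\ip{\omega_\Psi}{\g})$ with respect to $\mathcal N(0,I)$. We also use $P$ for the law of the resulting example.

\section{Lower Bound Analysis}\label{sec:analysis}

We first show that the examples have a large margin, and that every accurate classifier reveals information about $u_k$. We then show that fewer than $k$ rounds reveal almost nothing about $u_k$.

\begin{lemma}\label{lem:margin}
For every $u$, the unit vector $w_\star:=\Xi(u)/\|\Xi(u)\|$ satisfies $a^\top w_\star\ge k^{-3/2-\eta}$, except on an event of $P$-probability at most $\exp(-1.1^\ell)$.
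\end{lemma}
\begin{proof}
Plain types have $f(u)\ge\mu$. For a hidden type, $\ip{\g}{\Omega_\Psi(u)}$ is standard normal by \eqref{eq:omega}, and $|\Psi|/S\le(6/7)^\ell$. Hence $f(u)\ge\mu$ except with probability $\exp(-\frac12\delta^2(7/6)^{2\ell})$. By \eqref{eq:h}, Gaussian concentration and $S\le\sqrt D$, we have $\|\g\|\le3\sqrt D$ except with probability $3e^{-S^2/2}$.

To represent \eqref{eq:hidden} through \eqref{eq:feature}, use $e_{c_t}$ for a passed test, $(1,-e_{c_t})$ for a failed test, and $(\delta,-|\Psi|\g/S)$ for the last factor. A path has at most $L$ failed tests, so $\|a_f\|\le2^{L/2}(1+\|\g\|)+\mu\le R_0$. Plain types also have $\|a_f\|\le R_0$.

There are at most $2km^sN$ tensors \eqref{eq:feature}, each of squared norm at most $2^{L+1}$. Thus $\|\Xi(u)\|^2\le2^{L+3}km^sN$. Outside the two exceptional events, $a^\top w_\star=f(u)/(R_0\|\Xi(u)\|)$ is positive and
\[
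\frac1{a^\top w_\star}\le\frac{R_0\|\Xi(u)\|}\mu=\mathcal O(N^{3/2})\cdot k^{3/2}\cdot2^Lm^{s/2+1}\cdot(2q)^{B\ell/2}.
\]
By \eqref{eq:const} and $s/2+1\le s$, each of the three factors other than $k^{3/2}$ is at most $k^{\eta/3}$.
\end{proof}

Say that $w$ \emph{predicts} $u_k$ if $w(1)>0$ and, after scaling so that $w(1)=1$,
\[
w(\one[z_{k,\sigma}=c'])\ge-\mu\quad\text{for all }\sigma,c',\qquad\text{and}\qquad w(Y_{\{k\}})\ge\tfrac12 .
\]
This property depends on $u$ only through $u_k$.

\begin{lemma}\label{lem:sound}
If $\err_P(w)<\frac12S^{-3j-1}$, then $w$ predicts $u_k$. On the other hand, a fixed $w$ predicts a uniformly random $u_k$ with probability at most $36/m$.
\end{lemma}
\begin{proof}
Every type has probability at least $S^{-j}$, so $w(f)>0$ for all plain types. We may therefore scale $w$ so that $w(1)=1$, and then $w(\bar G_v)\ge-\mu$ for all $v$.

Fix a hidden type. By \eqref{eq:h}, the law of $\g$ dominates $p\,\mathcal N(S\omega_\Psi,I)$, and $w(f)$ is affine in $\g$. If $w(f)\le0$ at $\g=S\omega_\Psi$, then by symmetry the error is at least $pS^{-j}/2$, a contradiction. In view of \eqref{eq:omega}, this shows that $w(G_{v,\boldsymbol\sigma,c}\,(\delta-\Psi))+\mu>0$. Averaging over $\boldsymbol\sigma$ with the correct guesses gives
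\[
w(\bar G_v\Psi)\le\delta\,w(\bar G_v)+\mu\qquad\text{for all }\Psi\in\mathcal R_v .
\]
The right-hand side is nonnegative. Hence \eqref{eq:identity} and \eqref{eq:partition} yield
\[
1-w(Y_{\{k\}})\le N\sum_v\big(\delta\,w(\bar G_v)+\mu\big)\le N\big(\delta(L+1)+2k\mu\big)=\tfrac12 .
\]

For the second claim, suppose that $w(1)=1$ and that all $\pi_{\sigma,c'}:=w(\one[z_{k,\sigma}=c'])$ are at least $-\mu$. Since $\sum_{c'}\pi_{\sigma,c'}=1$, they are at most $2$. By \eqref{eq:ind}, $w(Y_{\{k\}})$ is the average of the $m$ variables $(q\pi_{\sigma,u_{k,\sigma}}-1)/(q-1)$. These are independent, have mean zero, and are bounded by $3$ in absolute value. Chebyshev's inequality completes the proof.
\end{proof}

Let $P_t$ be the law obtained from $P$ by making $\g$ standard Gaussian for all hidden types of time greater than $t$. It depends only on $u_1,\dots,u_t$. Let $\nu_t$ be the restriction of $P_t$ to those types. Then $\nu_t\le P_t$, and $\nu_t$ does not depend on $u$. We write $P\psi$ for the integral of a function $\psi$ of a record.

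\begin{lemma}\label{lem:hide}
Fix $t\ge1$ and the rows $u_1,\dots,u_{t-1}$. For every fixed function $\psi$ with $0\le\psi\le M$,
\[
\E_{u_t,\dots,u_k}\,|P\psi-P_t\psi|\le S^{-6Cj}\big(\nu_t\psi+e^{-2S}M\big).
\]
\end{lemma}
\begin{proof}
It suffices to treat $M=1$ and one hidden type of time greater than $t$, and then to average over types. All terms of its relation have time at least $t$.

Let $u$ and $u'$ be independent given the fixed rows, and let $\omega,\omega'$ be the corresponding vectors $\omega_\Psi$. Then $\ip\omega{\omega'}$ is a convex combination of the numbers $\ip{\Phi_\tau(u)}{\Phi_\tau(u')}$. Each of these is a product of two averages over $\sigma$, both in $[-1,1]$. Consider an average $\rho$ that involves the latest row of $\tau$. Its $m$ summands are independent, lie in $[-1,1]$, and have mean zero because $\sum_c\phi(c)=0$. Hoeffding's lemma gives $\E e^{\sqrt m|\rho|}\le2e^{1/2}\le4$. By convexity,
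\begin{equation}\label{eq:corr}
\E|\ip\omega{\omega'}|^n\le4\,n!\,m^{-n/2}\qquad\text{for all }n\ge1 .
\end{equation}

Below, $\g$ is standard Gaussian. Let $\varsigma(u)$ be the sign of $\E_\g[\psi(\g)h(\ip\omega\g)]$, and put $W(\g):=\E_u[\varsigma(u)h(\ip\omega\g)]$. The quantity to be bounded is $\E_\g[\psi W]$. Since $\E_\g H_n(\ip\omega\g)H_n(\ip{\omega'}\g)=\ip\omega{\omega'}^n$, Lemma~\ref{lem:h} and \eqref{eq:corr} show that the degree-$n$ Hermite component of $W$ satisfies $\|W_n\|_2\le4S^nm^{-n/4}$. It vanishes for $n\le2j$.

Gaussian hypercontractivity \cite{janson} states that $\|W_n\|_r\le(r-1)^{n/2}\|W_n\|_2$ for $r\ge2$. With $r:=2S\le S^2$, we obtain
\[
\|W\|_r\le\sum_{n>2j}4\,(S^2m^{-1/4})^n=\sum_{n>2j}4S^{-3Cn}\le S^{-6Cj}/e .
\]
Finally, $\|\psi\|_{r/(r-1)}\le(\E_\g\psi)^{1-1/r}\le e\,(\E_\g\psi+e^{-r})$. H\"older's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:rounds}
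Consider a $b$-limited protocol with $b\le S$ and $T<k$ rounds, run on examples from $P$. The law of $(u,\Pi_T)$ is within total variation distance $KT(e^{-S}+2S^{-6Cj})$ of a law under which $\Pi_T$ is independent of $u_k$.
\end{lemma}
\begin{proof}
Fix the public coins, and regard $\Lambda_{i,t}$ as a function of a record. Given $u$ and $\Pi_{t-1}$, the messages of round $t$ are independent, and machine $i$ sends $y_{i,t}$ with probability $P\Lambda_{i,t}/P\Lambda_{i,t-1}$. Define a hybrid process in which this probability is replaced by $P_t\Lambda_{i,t}/P_t\Lambda_{i,t-1}$. This is well defined because $P$ and $P_t$ have the same null sets. In the hybrid, $\Pi_t$ is generated from $u_1,\dots,u_t$ alone. In particular, $\Pi_T$ is independent of $u_k$.

Give the two processes the same $u$, and couple each message optimally as long as the transcripts agree. Call machine $i$ \emph{bad} in round $t$ if $P\Lambda_{i,t-1}<e^{-S}\bar\Lambda_{i,t-1}$. In the true process, $\bar\Lambda_{i,t}/P\Lambda_{i,t}$ is a nonnegative supermartingale starting at $1$. So a given machine is bad in a given round with probability at most $e^{-S}$.

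Now fix $i$, $t$ and $\Pi_{t-1}$. Write $\Lambda:=\Lambda_{i,t-1}$, and write $\Lambda_y$ for $\Lambda_{i,t}$ when the new message is $y$. Define $\bar\Lambda$ and $\bar\Lambda_y$ in the same way. Then $\sum_y\Lambda_y=\Lambda$ and $\sum_y\bar\Lambda_y=\bar\Lambda$. If machine $i$ is not bad, the total variation distance between its two message laws is at most
\begin{equation}\label{eq:tv}
\frac{\sum_y|P\Lambda_y-P_t\Lambda_y|}{\max\{P\Lambda,\,P_t\Lambda\}}\le\frac{\sum_y|P\Lambda_y-P_t\Lambda_y|}{\max\{e^{-S}\bar\Lambda,\,\nu_t\Lambda\}} .
\end{equation}
The last denominator does not depend on $u$. In the hybrid, the rows $u_t,\dots,u_k$ are uniform given $\Pi_{t-1}$ and the earlier rows. By Assumption~\ref{asm}, Lemma~\ref{lem:hide} applies to $\Lambda_y$ with $M=e^S\bar\Lambda_y$. Summing over $y$, the expected numerator is at most $S^{-6Cj}(\nu_t\Lambda+e^{-S}\bar\Lambda)$. The right-hand side of \eqref{eq:tv} thus has expectation at most $2S^{-6Cj}$ in the hybrid.

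The probability that the transcripts agree before round $t$, and that machine $i$ then sends different messages, is therefore at most $e^{-S}+2S^{-6Cj}$. Sum over $i$ and $t$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:lower}
For all $\eta\in(0,1/2)$ and $C\ge1$, there are constants $A,c>0$ such that the following holds for all sufficiently small $\gamma$, with $\epsilon:=\gamma^A$ and some dimension $d\le1/\epsilon$. For every $b$-limited protocol with
\[
b\le\gamma^{-c},\qquad K\le\epsilon^{-C},\qquad T\le\gamma^{-2/3+\eta},
\]
there is a distribution $\D$ on the unit ball of $\R^d$, with margin $\gamma$, on which the output satisfies $\err_\D(w)\le\epsilon$ with probability less than $1/10$.
\end{theorem}
\begin{proof}
We may assume that $C$ is an integer. Let $\ell$ be the largest integer with $k^{3/2+\eta}\le1/\gamma$. Then $k\ge B^{-s}\gamma^{-2/3+4\eta/9}>T$. Define $c$ by $S=k^{2c(3/2+\eta)}$; it does not depend on $\ell$. Let $A:=8jc$. Then $b\le S$ and $S^{4j}\le1/\epsilon\le(7S)^{4j}$. In particular, $d\le1/\epsilon$.

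Let $\D_u$ be $P$ conditioned on the event $a^\top w_\star\ge k^{-3/2-\eta}$. It has margin $\gamma$. By Lemma~\ref{lem:margin}, running the protocol on $P$ in place of $\D_u$ changes probabilities by at most $K\exp(-1.1^\ell)$. Also, $\err_{\D_u}(w)\le\epsilon$ implies
\[
\err_P(w)\le S^{-4j}+\exp(-1.1^\ell)<\tfrac12S^{-3j-1},
\]
so that $w$ predicts $u_k$. By Lemmas~\ref{lem:sound} and~\ref{lem:rounds}, the success probability, averaged over $u$, is at most
\[
K\exp(-1.1^\ell)+KT\big(e^{-S}+2S^{-6Cj}\big)+36/m .
\]
Since $KT\le(7S)^{4Cj}S^j$, this tends to zero as $\ell\to\infty$.
\end{proof}

Theorem~\ref{thm:upper} uses $\epsilon^{-C}$ machines on these instances for an absolute constant $C$. So $2/3$ is the optimal exponent for every sufficiently large $C$.

\subsection{Logistic Regression and the SVM}

\begin{corollary}\label{cor:loss}
In the setting of Theorem~\ref{thm:lower}, no such protocol solves, to accuracy $\epsilon/8$ with probability $2/3$, either \eqref{eq:logistic} with $R=\ln(8/\epsilon)/\gamma$ or \eqref{eq:svm} with $\lambda=\epsilon\gamma^2/4$. If $C\ge4$ and $K=\lfloor\epsilon^{-C}\rfloor$, the same holds for the empirical problems on the $K$ examples.
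\end{corollary}
\begin{proof}
For the distribution $\D_u$ and for any sample from it, the points $Rw_\star$ and $w_\star/\gamma$ show that the two optimal values are at most $\epsilon/8$. Both losses are at least $\ln2$ on a misclassified example. An $(\epsilon/8)$-optimal point therefore has error at most $\epsilon/2$. In the empirical case, the Vapnik--Chervonenkis bound shows that, with probability $9/10$, empirical and true errors differ uniformly by $\mathcal O(\sqrt{d/K})=\mathcal O(\epsilon^{3/2})$. In either case, Theorem~\ref{thm:lower} applies.
\end{proof}

For logistic regression at inverse-polynomial accuracy, the optimal number of rounds is thus $R^{2/3+o(1)}$. For the SVM, $\lambda\epsilon$ is a constant times a power of $\gamma$. The number of rounds must therefore be polynomial in $1/(\lambda\epsilon)$, as it is for accelerated \textsc{CoCoA+}.

\subsection{Methods Based on Averages}

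Many methods use the data only through sums computed across the machines, whatever the number of examples on each.

\begin{corollary}\label{cor:sq}
For every $C'$, the conclusion of Theorem~\ref{thm:lower} holds, with $1/5$ in place of $1/10$, for methods that in each round request $\E_\D\psi(a)$ for at most $\epsilon^{-C'}$ arbitrary functions $\psi$ with values in $[-1,1]$, and must tolerate errors of size $\epsilon^{C'}$ in the answers.
\end{corollary}
\begin{proof}
By Section~\ref{sec:avg}, such a method can be simulated with probability $9/10$, in the same number of rounds, by $\epsilon^{-3C'-2}$ machines that each send one bit. Take $C=3C'+2$.
\end{proof}

In particular, inexact access to gradients, Hessians and derivative tensors of any fixed order, at polynomially many points per round, cannot improve the exponent $2/3$ for logistic regression.

\section{Conclusion}

We have shown that, with polynomially many private or bandwidth-limited machines, training a large-margin linear classifier to inverse-polynomial error takes $\gamma^{-2/3+o(1)}$ rounds. Three questions remain open. First, our accuracy exponent $A$ depends on $C$ and $\eta$, so we do not obtain the optimal exponent for the SVM as a function of $\lambda\epsilon$. Second, our bound concerns linear outputs with small error, whereas the one-round bound of \cite{dagf} also covers constant error. Third, Theorem~\ref{thm:lower} does not treat unrestricted messages from machines that each hold many independent examples.

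\end{document}
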